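\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\Hr}{\mathcal H_{\mathrm{rad}}}

\title{The hierarchical renormalization group has all its multicritical fixed points, and more}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We treat the renormalization group map of Dyson's hierarchical model as an operator-splitting scheme with a modified energy. For scalar or rotation invariant spins with an arbitrary distribution, every normalized orbit converges. We construct a multicritical fixed point of each order $k$ in the whole range $2<d<2k/(k-1)$. For spins with many components we construct further fixed points above these thresholds, in particular for every $3<d<4$. This proves, in the hierarchical setting, the existence of one of the non-perturbative families predicted by Yabunaka and Delamotte.
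\end{abstract}

\section{Introduction}

We consider the hierarchical ferromagnet of Dyson \cite{Dy} with spins in $\R^m$. Fix an integer $N\ge2$ and a real number $d>2$, which plays the role of the dimension. Put
\[
\rho=N^{-\frac{d-2}{2d}},\qquad \tau=1-\rho^2,\qquad \kappa=\frac{N\rho^2-1}{N\tau},
\]
so that $\rho<1<N\rho^2$. The single-spin law $\mu$ is a probability measure on $\R^m$ with
\begin{equation}\label{mu}
\int e^{C|\sigma|^2}\,d\mu(\sigma)<\infty\qquad\text{for all }C>0.
\end{equation}
For $0\le j\le n$, divide $\Lambda_n=\{1,\dots,N^n\}$ into consecutive $j$-blocks $\Lambda$ of length $N^j$, and set $S_\Lambda=(N\rho)^{-j}\sum_{i\in\Lambda}\sigma_i$. At inverse temperature $\beta>0$, the Gibbs state $\langle\cdot\rangle_n$ is proportional to
\[
\exp\Big(\frac\beta2\sum_{j=1}^n\ \sum_{j\text{-blocks }\Lambda}|S_\Lambda|^2\Big)\prod_{i\in\Lambda_n}d\mu(\sigma_i).
\]
The object of interest is the law of $S_n=S_{\Lambda_n}$ for large $n$.

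Let $\gamma$ be the standard Gaussian measure on $\R^m$, and define
\begin{equation}\label{RG}
Pu(x)=\int u(\rho x+\sqrt\tau\,y)\,d\gamma(y),\qquad \cR u=P(u^N).
\end{equation}
With $b=\sqrt{\beta/(N\tau)}$ and $v(x)=e^{-\kappa|x|^2/2}\int e^{bx\cdot\sigma}d\mu(\sigma)$, one has
\begin{equation}\label{lap}
\cR^nv(x)=Z_n\,e^{-\kappa|x|^2/2}\big\langle e^{bx\cdot S_n}\big\rangle_n
\end{equation}
for constants $Z_n>0$. Thus $\cR$ is the exact renormalization group map of the model. Besides $0$, it has the Gaussian fixed point $1$ and the high-temperature fixed point
\[
H(x)=h_0e^{-\kappa|x|^2/2},\qquad h_0^{N-1}=(N\rho^2)^{m/2}.
\]
On radial functions, the linearization at $1$ has the eigenvalues $N\rho^{2k}$, $k\ge0$. For $k\ge2$,
\[
N\rho^{2k}>1\quad\Longleftrightarrow\quad d<d_k:=\frac{2k}{k-1}.
\]
We say that a bounded positive radial fixed point $f$ has \emph{order $k$} if $f-1$, as a function of $|x|$, has exactly $k$ zeros, changes sign at each, and is negative beyond the last. For $m=1$ this means that the potential $-\log f$ is negative on exactly $k$ intervals, its wells. Order $2$ corresponds to critical points, order $3$ to tricritical points, and so on.

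The standard picture of the renormalization group raises three questions. Do orbits always tend to fixed points? Does a fixed point of order $k$ exist for all $2<d<d_k$? Can one exist for $d>d_k$?

The classical rigorous work concerns order $2$. Bleher and Sinai \cite{BS} constructed this fixed point for $d$ close to $4$ and proved convergence for nearby data; see also \cite{CE,Bl}. Gaw\c edzki and Kupiainen \cite{GK} treated $d$ close to $4$ and large $m$. Koch and Wittwer \cite{KW} treated $d=3$, and Hara, Hattori and Watanabe \cite{HHW} proved that the critical Ising orbit has a Gaussian limit for $d=4$. Both of these proofs are computer-assisted. The restrictions in this literature are discussed in \cite{Hu}.

For $k\ge3$ we know only of local expansions at $d_k$ and numerical computations \cite{PPW}. Felder \cite{Fe} obtained the whole multicritical family for scalar spins in the local potential approximation. There the fixed point equation is an ordinary differential equation, whereas \eqref{RG} is nonlocal. Concerning the third question, Yabunaka and Delamotte \cite{YD1,YD2} found unexpected multicritical fixed points of the $O(m)$ model for large $m$, including dimensions above $3$. Their evidence is numerical and asymptotic, within truncated flow equations. We know of no proof in a spin model.

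Our starting point is that $\cR$ is an operator-splitting step. The operator $P$ is a time step of $\partial_tu=\Delta u-x\cdot\nabla u$, and $u\mapsto u^N$ is a time step of $\partial_tu=u\log u$. For the Cahn--Hilliard equation, Li and Quan \cite{LQ} inverted the linear propagator to turn a splitting step into an implicit scheme. They obtained a modified energy and combined it with an $L^\infty$ bound. The corresponding energy here is
\begin{equation}\label{E}
E(u)=\frac12\big\|(P^{-1}-1)^{\frac12}u\big\|_{L^2(\gamma)}^2+\int\Big(\frac{u^2}2-\frac{u^{N+1}}{N+1}\Big)d\gamma .
\end{equation}
It decreases along orbits, and all our arguments take place in the Hilbert space on which $\cR$ is its gradient descent. We first answer the question of convergence.

\begin{thm}[Convergence]\label{thmA}
Let $\mu$ satisfy \eqref{mu} and let $\beta>0$. Assume that $m=1$ or that $\mu$ is rotation invariant. If $\sup_n\langle|S_n|^2\rangle_n<\infty$, then $S_n$ converges in distribution, with all moments, to a random variable $S$. The function $e^{-\kappa|x|^2/2}\,\mathbb Ee^{bx\cdot S}$ is a multiple of a fixed point of $\cR$.
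\end{thm}

\begin{rem}
No correlation inequality or Lee--Yang property is assumed, and for $m=1$ the measure $\mu$ need not be even. Theorem \ref{thmA} follows from Theorem \ref{thm32}, which also gives convergence of the normalized orbit when the second moments are unbounded.
\end{rem}

Next we construct the multicritical fixed points.

\begin{thm}[Multicritical fixed points]\label{thmB}
Let $N\ge2$, $m\ge1$, $k\ge2$ and $2<d<d_k$. Then $\cR$ has a fixed point of order $k$.
\end{thm}

\begin{rem}\label{remB}
Our interest is in $k\ge3$; the proof does not distinguish the case $k=2$. By Lemma \ref{law}, each of these fixed points gives a non-Gaussian law $\mu$ satisfying \eqref{mu} such that, at $\beta=1$, every $S_n$ has law $\mu$. For $m=1$ the linearization has at least $k-1$ expanding even directions besides the normalization. We make no claim of uniqueness.
\end{rem}

Finally, the thresholds $d_k$ are not sharp when $m$ is large.

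\begin{thm}[Fixed points above the threshold]\label{thmC}
Let $k\ge3$ be odd and let $d_k<d<d_{k-1}$. For all $m\ge m_0(N,d)$, the map $\cR$ has a fixed point $f$ of order $k$. On radial functions, the linearization at $f$ has exactly $k+1$ eigenvalues larger than $1$, and $1$ is not an eigenvalue. Moreover $E(f)>E(1)$.
\end{thm}

\begin{rem}
The case $k=3$ is the range $3<d<4$. One eigenvalue is the trivial one, $N$, with eigenfunction $f$. So $f$ has three relevant directions, like the fixed point called $C_3$ in \cite{YD1}. Since $E(f)>E(1)$, no bounded orbit leads from the Gaussian fixed point to $f$. We do not construct the second family $C_2$ of \cite{YD1}, and we do not treat the endpoint $d=3$.
\end{rem}

Several other ideas are borrowed. The gradient structure of the local potential approximation is due to Zumbach \cite{Zu}, and monotone quantities like \eqref{E} occur in \cite{Bo,MW}. Convergence in the presence of a one-dimensional kernel follows the pattern of \cite{HR}. The use of Schauder's theorem on a $k$-th eigenfunction goes back to Wolkowisky \cite{Wo}. Gluing the high-temperature solution to another fixed point is suggested by the cusped potentials of \cite{YD2}.

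Section 2 contains notation and four lemmas. Section 3 studies the iteration and proves Theorem \ref{thmA}. Theorems \ref{thmB} and \ref{thmC} are proved in Sections 4 and 5.

\section{Notation and preliminaries}

We write $\|\cdot\|_p$ for the norm of $L^p(\gamma)$, and $X\lesssim Y$ for $X\le CY$. For $m=1$, radial means even.

Let $G_{a,z}(x)=e^{-a|x-z|^2/2}$. Completing the square gives
\begin{equation}\label{gauss}
\cR G_{a,z}=(1+Na\tau)^{-m/2}G_{\Phi(a),\,z/\rho},\qquad \Phi(a)=\frac{N\rho^2a}{1+Na\tau}.
\end{equation}
Since $1/\Phi(a)-1/\kappa=(N\rho^2)^{-1}(1/a-1/\kappa)$, we have $\Phi(\kappa)=\kappa$ and $\Phi^j(a)\to\kappa$ for every $a>0$. Taking $a=\kappa$ and $z=\rho bs/\kappa$ yields
\[
P\big(e^{-N\kappa|\cdot|^2/2+N\rho b\,s\cdot(\cdot)}\big)(x)=(N\rho^2)^{-m/2}e^{\beta|s|^2/2}\,e^{-\kappa|x|^2/2+bs\cdot x}.
\]
The state on $\Lambda_{n+1}$ is the product of $N$ copies of the state on $\Lambda_n$, tilted by $e^{\beta|S_{n+1}|^2/2}$. So \eqref{lap} follows by induction. The inequality $\log\mathbb Ee^X\le\mathbb E(Xe^X)/\mathbb Ee^X$ also gives
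\begin{equation}\label{Z}
\log Z_{n+1}\le N\log Z_n+\tfrac\beta2\langle|S_{n+1}|^2\rangle_{n+1}.
\end{equation}
Laplace transforms of positive measures are log-convex. Hence, if $e^{a|x|^2/2}u(x)$ is such a transform and $u$ attains its maximum at $z$, then
\begin{equation}\label{below}
u\ge u(z)\,G_{a,z}.
\end{equation}

The operator $P$ is compact and positive definite on $L^2(\gamma)$, with eigenvalues $\rho^j$. On radial functions its eigenvalues are $\rho^{2j}$, each simple. Its kernel with respect to $\gamma$ is
\[
p(x,y)=\tau^{-m/2}\exp\frac{2\rho\,x\cdot y-\rho^2|x|^2-\rho^2|y|^2}{2\tau}.
\]
The Cauchy--Schwarz inequality gives, for $t>0$ and $z=\rho^{2t}$,
\begin{equation}\label{pt}
|P^tu(x)|^2\le(1-z^2)^{-m/2}e^{z|x|^2}\|u\|_2^2 .
\end{equation}
The energy space is $\cH=P^{1/2}L^2(\gamma)$, with $\|u\|_*=\|P^{-1/2}u\|_2\ge\|u\|_2$. Its radial subspace is $\Hr$. The embedding $\cH\subset L^2(\gamma)$ is compact, and convergence in $\cH$ implies locally uniform convergence by \eqref{pt}. In this notation
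\[
E(u)=\frac12\|u\|_*^2-\frac1{N+1}\int u^{N+1}d\gamma .
\]
For bounded measurable $a$, put $K_ah=P(ah)$. Then $\langle K_ah,h'\rangle_*=\int ahh'\,d\gamma$. So $K_a$ is compact and self-adjoint on $\cH$, and $\|K_a\|\le\|K_{a'}\|$ whenever $|a|\le a'$.

\begin{lem}\label{nelson}
With $\vartheta=\frac{1-\rho}{1+\rho}$, we have $\|K_a\|\le\|a\|_{1/\vartheta}$. In particular, $K_a$ is norm continuous under bounded convergence of $a$ in measure.
\end{lem}

\begin{proof}
Nelson's hypercontractive inequality \cite{Ne} states that $\|P^{1/2}g\|_{1+1/\rho}\le\|g\|_2$ in every dimension. Apply H\"older's inequality to $\int ah^2d\gamma$.
\end{proof}

The next lemma is the Gantmacher--Krein oscillation theorem in our setting; see \cite{Ka}.

\begin{lem}\label{osc}
Let $a$ be bounded and positive. Either let $m=1$, $I=\R$ and consider $K_a$ on $\cH$, or let $a$ be radial, $I=[0,\infty)$ and consider $K_a$ on $\Hr$. Then the eigenvalues $\lambda_0>\lambda_1>\dots>0$ are simple. The $k$-th eigenfunction has exactly $k$ zeros in $I$ and changes sign at each.

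Let $\phi_k$ be the $k$-th eigenfunction with $\|\phi_k\|_*=1$ that is positive to the right of its zeros. Then $\lambda_k$ and $\phi_k\in\cH$ are continuous under bounded convergence of $a$ in measure.
\end{lem}

\begin{proof}
Up to positive factors depending on one variable, the kernel on $I$ is $e^{\rho rr'/\tau}$ in the first case. In the second it is $\sum_lc_l(rr')^{2l}$ with all $c_l>0$. In both cases $\det[p(r_i,r_j')]>0$ for strictly increasing tuples. In the second case this follows from the Cauchy--Binet formula and the positivity of generalized Vandermonde determinants.

Regard $K_a$ as a compact positive definite operator on $L^2(a\,d\gamma)$. Its $(k+1)$-st exterior power has a strictly positive kernel on $\{r_0<\dots<r_k\}$. By the Perron--Frobenius--Jentzsch theorem, the top eigenvalue $\lambda_0\cdots\lambda_k$ is simple and has a strictly positive eigenfunction. Hence $\lambda_k>\lambda_{k+1}$, and the signs can be chosen successively so that
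\begin{equation}\label{det}
\det[\phi_i(r_j)]_{0\le i,j\le k}>0\qquad\text{for all }r_0<\dots<r_k\text{ in }I.
\end{equation}

Thus $\phi_k$ has at most $k$ zeros. Suppose it had only $l<k$ sign changes. By \eqref{det}, some combination of $\phi_0,\dots,\phi_l$ would change sign at exactly the same points, which contradicts orthogonality in $L^2(a\,d\gamma)$. Taking $r_0,\dots,r_{k-1}$ in \eqref{det} to be the zeros of $\phi_k$ shows that $\phi_k>0$ to their right. Continuity follows from Lemma \ref{nelson} and simplicity, since \eqref{det} fixes the signs.
\end{proof}

We shall truncate the nonlinearity at the level $M$ defined by
\[
M^{N-1}=(N+1)^{m/2}.
\]
Note that $M>h_0>1$. Fix a bounded nondecreasing function $\Theta\in C^1(\R)$, with bounded derivative, such that $\Theta(t)=0$ for $t\le0$ and $\Theta(t)=t^N$ on $[0,M]$. The following $L^\infty$ bound will remove the truncation.

\begin{lem}\label{trunc}
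Let $F\ge0$ be bounded and measurable, and let $f=PF$. If $F\ge\min(f,M)^N$, and $f\le1$ outside a ball, then $f\le M$ everywhere.
\end{lem}

\begin{proof}
Otherwise $f$ attains a maximum $f(z_0)>M$. Since $e^{\rho^2|x|^2/2\tau}f$ is a Laplace transform, \eqref{below} gives $f\ge f(z_0)G_{\rho^2/\tau,z_0}$. As $\rho<1$, it follows that $f\ge MG_{1/\tau,z}$ for all $z$ close to $z_0$. Choose such a $z\neq0$. Then $F\ge(MG_{1/\tau,z})^N$, and \eqref{gauss} gives
\[
f\ge M^N(N+1)^{-m/2}G_{\Phi(1/\tau),z/\rho}\ge MG_{1/\tau,z/\rho}.
\]
By iteration $f(\rho^{-j}z)\ge M>1$ for all $j$, a contradiction.
\end{proof}

\begin{lem}\label{law}
Let $f$ be a bounded positive fixed point with $f<1$ on $\{|x|\ge R\}$. For $\beta=1$ there is a probability measure $\mu$ satisfying \eqref{mu} whose function $v$ equals $f/f(0)$. Consequently every $S_n$ has law $\mu$.
\end{lem}

\begin{proof}
Let $\mathcal M_a$ be the set of positive mixtures of the functions $G_{a,z}$, $z\in\R^m$. A product of $N$ such Gaussians is a multiple of some $G_{a,z}^N$, so $\cR\mathcal M_a\subset\mathcal M_{\Phi(a)}$. Since $f\in\mathcal M_{\rho^2/\tau}$, the function $e^{a_j|x|^2/2}f$ is a Laplace transform for a sequence $a_j\to\kappa$. By the continuity theorem, so is $e^{\kappa|x|^2/2}f$. This defines $\mu$.

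Next we show that $f\to0$ at infinity. Consider the identity $1-f=P(1-f^N)$ at a point $x$ with $|x|\to\infty$. The ball $\{|y|\le R\}$ contributes $O(e^{-(\rho|x|-R)^2/2\tau})$. This is negligible compared with the positive contribution of $\{R+1\le|y|\le R+2\}$. The region $\{R\le|y|\le|x|\}$ carries mass $1-o(1)$. Therefore
\[
1-f(x)\ge(1-o(1))\min_{R\le|y|\le|x|}\big(1-f(y)^N\big).
\]
Let $\ell=\limsup_{|x|\to\infty}f$. If $\ell=1$, the maximizers $x_j$ of $f$ on $\{R\le|y|\le j\}$ tend to infinity and $f(x_j)\to1$. They satisfy $1-f(x_j)\ge(N-o(1))(1-f(x_j))$, which is impossible. So $\ell<1$, and $\ell\le\ell^N$ forces $\ell=0$.

Choose $\rho_1<\rho$ with $N\rho_1^2>1$, and let $\omega(r)=\sup_{|x|\ge r}f$. Then
\[
\omega(r)\le\omega(\rho_1r)^N+Ce^{-cr^2}.
\]
Take $r_0$ large and then $a>0$ small. The bound $\omega(r)\le\frac12e^{-ar^2}$ holds on $[\rho_1r_0,r_0]$, and the last inequality propagates it to all $r\ge r_0$. By \eqref{gauss}, $f\le C_jG_{\Phi^j(2a),0}$ for every $j$. Hence $\log\int e^{bx\cdot\sigma}d\mu\le o(|x|^2)$. Integrating this bound against Gaussians in $x$ gives \eqref{mu}. The last assertion follows from \eqref{lap}.
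\end{proof}

\section{Analysis of the propagator $\cR$}

\begin{thm}[One-step energy inequality]\label{thm31}
Let $w\in\cH$ be bounded and nonnegative, and let $u=\cR w$. Then
\[
E(u)+\tfrac12\|u-w\|_*^2\le E(w).
\]
\end{thm}

\begin{proof}
As in \cite{LQ}, invert the linear step to get $P^{-1}u=w^N$, and pair with $u-w$. By convexity of $t^{N+1}$ on $[0,\infty)$,
\[
\tfrac12\big(\|u\|_*^2-\|w\|_*^2+\|u-w\|_*^2\big)=\int w^N(u-w)\,d\gamma\le\int\frac{u^{N+1}-w^{N+1}}{N+1}\,d\gamma.\qedhere
\]
\end{proof}

The energy is useful only together with a uniform $L^\infty$ bound. Such a bound holds after the free energy has been subtracted.

\begin{lem}\label{sup}
There is $p_*\in\R$ such that $u_n=\cR^n(e^{-p_*}v)$ satisfies $1\le\max u_n\le h_0$ for all $n\ge0$.
\end{lem}

\begin{proof}
By \eqref{mu}, $v$ vanishes at infinity, and so does each $\cR^nv$. Let $M_n=\max\cR^nv$. Clearly $M_{n+1}\le M_n^N$. By \eqref{lap} and \eqref{below}, $\cR^nv\ge M_nG_{\kappa,z}$ for some $z$, so \eqref{gauss} gives $M_{n+1}/h_0\ge(M_n/h_0)^N$.

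Thus $N^{-n}\log M_n$ is nonincreasing and $N^{-n}\log(M_n/h_0)$ is nondecreasing. Their common limit $p_*$ satisfies $0\le\log M_n-N^np_*\le\log h_0$.
\end{proof}

\begin{thm}\label{thm32}
Let $\mu$ satisfy \eqref{mu}, let $\beta>0$, and let $u_n$ be as in Lemma \ref{sup}.
\begin{enumerate}
\item[(i)] The sequence $(u_n)_{n\ge1}$ is precompact in $\cH$, we have $\sum_{n\ge1}\|u_{n+1}-u_n\|_*^2<\infty$, and every limit point is a fixed point.
\item[(ii)] If $m=1$ or $\mu$ is rotation invariant, then $u_n$ converges in $\cH$.
\item[(iii)] If $\sup_n\langle|S_n|^2\rangle_n<\infty$, then $\inf_nu_n(0)>0$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) The map $P:L^2(\gamma)\to\cH$ is compact, and $0\le u_n\le h_0$. This gives precompactness and $E(u_n)\ge-h_0^{N+1}$. Theorem \ref{thm31} gives the summability. Hence the set $\Omega$ of limit points is compact and connected. It consists of fixed points with values in $[0,h_0]$, and $E$ equals $E_\infty=\lim E(u_n)$ on it.

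(ii) Work in $\cH$ if $m=1$, and in $\Hr$ otherwise. In $E$, replace $t^{N+1}/(N+1)$ by $\int_0^t\Theta$. This changes nothing on the orbit or on $\Omega$. Now
\[
\nabla E(u)=u-P\Theta(u),\qquad \nabla E(u_n)=u_n-u_{n+1}.
\]
The map $\nabla E$ is Lipschitz. By Lemma \ref{nelson} it is $C^1$, with derivative $I-K_{\Theta'(u)}$.

Suppose that $\Omega$ is not a single point, and take $f\in\Omega$ with $f\ne0$. Then $f>0$. By Lemma \ref{osc}, the kernel of $I-K_{Nf^{N-1}}$ has dimension at most one. It is not trivial, since otherwise $f$ would be isolated in $\Omega$. Let $e$ span it, and let $Q$ be the orthogonal projection onto $e^\perp$.

The map $u\mapsto(Q\nabla E(u),\langle u-f,e\rangle_*)$ has a Lipschitz local inverse $\Gamma(y,s)$ near $f$. All fixed points near $f$ lie on the curve $s\mapsto\Gamma(0,s)$. Since $\Omega$ is a nontrivial continuum, it contains an open arc of this curve. Let $f^*$ be a point of the arc.

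For $u=\Gamma(y,s)$ near $f^*$, the point $\Gamma(0,s)$ belongs to $\Omega$, and its distance from $u$ is at most $C\|\nabla E(u)\|_*$. It is a critical point of energy $E_\infty$, so
\[
|E(u)-E_\infty|\le C\|\nabla E(u)\|_*^2 .
\]
Put $e_n=E(u_n)-E_\infty\ge0$ and $\delta_n=\|u_{n+1}-u_n\|_*$. While $u_n$ is near $f^*$, we have $\sqrt{e_n}\le C\delta_n$ and $\delta_n^2\le2(e_n-e_{n+1})$. Hence
\[
\delta_n\le C\big(\sqrt{e_n}-\sqrt{e_{n+1}}\big).
\]
Start at a time when $\|u_n-f^*\|_*$ and $e_n$ are both small. Summing shows that the orbit stays near $f^*$ and has finite length. So it converges, a contradiction.

(iii) Suppose that $u_n\le\frac12$ on $\{|x|\ge r\}$. Then $u_{n+1}\le\frac14+h_0^N\gamma\{\sqrt\tau|y|\ge C_0\}\le\frac12$ on $\{\rho|x|\ge r+C_0\}$, for a suitable constant $C_0$. Hence the maximum of $u_n$ is attained at distance $O(\rho^{-n})$ from the origin. By \eqref{below},
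\[
\log u_n(0)\ge-C\rho^{-2n}.
\]
On the other hand, \eqref{Z} gives $\log u_{n+1}(0)\le N\log u_n(0)+C_1$. If $\log u_n(0)<-C_1/(N-1)$ for one $n$, then $\log u_n(0)\le-cN^n$ for all large $n$. This is impossible, because $\rho^{-2}<N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By Theorem \ref{thm32}, $u_n$ converges locally uniformly to a fixed point $f$ with $f(0)>0$. By \eqref{lap}, $\langle e^{bx\cdot S_n}\rangle_n\to e^{\kappa|x|^2/2}f(x)/f(0)$ for every $x\in\R^m$. This implies convergence in distribution and of all moments.
\end{proof}

\section{Proof of Theorem \ref{thmB}}

Define
\[
q(t)=\frac{\Theta(1+t)-1}{t}\quad(t\ne0),\qquad q(0)=N.
\]
This function is continuous, positive and bounded, and $|q(t)-N|\lesssim\min(|t|,1)$. The function $f=1+g$ solves $f=P\Theta(f)$ if and only if $g=K_{q(g)}g$. We look for a solution in which $g$ is the $k$-th eigenfunction of $K_{q(g)}$.

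Let $\mathcal D$ be the closed unit ball of $\Hr$. It is a compact convex subset of $L^2(\gamma)$. For $s>0$ and $\psi\in\mathcal D$, let $\lambda(s,\psi)$ and $\phi(s,\psi)$ be the $k$-th eigenvalue and eigenfunction of $K_{q(s\psi)}$, normalized as in Lemma \ref{osc}. They are continuous in $(s,\psi)\in(0,\infty)\times L^2(\gamma)$.

As $s\to0$, Lemma \ref{nelson} shows that $K_{q(s\psi)}\to NP$ in norm, uniformly in $\psi\in\mathcal D$. Since $N\rho^{2k}>1$, we can fix $s_0>0$ such that
\begin{equation}\label{s0}
\lambda(s_0,\psi)>1\qquad\text{for all }\psi\in\mathcal D.
\end{equation}
Fix also $s_1>\max(s_0,\sup|\Theta-1|)$. By Schauder's theorem, the continuous map
\[
(s,\psi)\longmapsto\Big(\min\big\{s_1,\max\{s_0,\,s\lambda(s,\psi)\}\big\},\ -\phi(s,\psi)\Big)
\]
of $[s_0,s_1]\times\mathcal D$ into itself has a fixed point $(s,\psi)$.

By \eqref{s0}, $s\ne s_0$. Since $\psi$ is a unit eigenfunction,
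\[
\lambda(s,\psi)=\int q(s\psi)\psi^2d\gamma=\frac1s\int\big(\Theta(1+s\psi)-1\big)\psi\,d\gamma\le\frac{\sup|\Theta-1|}{s}.
\]
So $s=s_1$ would give $\lambda<1$, and the first component would not be fixed. Hence $s_0<s<s_1$, which forces $\lambda(s,\psi)=1$.

Thus $f=1+s\psi$ solves $f=P\Theta(f)$. It is bounded and nonnegative. It is not identically zero, since $f-1$ changes sign, and so it is positive. By Lemma \ref{osc}, $f-1$ has exactly $k$ zeros in $|x|$, changes sign at each, and is negative beyond the last. Lemma \ref{trunc} with $F=\Theta(f)$ gives $f\le M$. Therefore $\Theta(f)=f^N$, and $f$ is a fixed point of order $k$. \qed

\medskip
It remains to justify the count in Remark \ref{remB}. Let $m=1$. Differentiating $f=P(f^N)$ gives $K_{Nf^{N-1}}f'=\rho^{-1}f'$. The function $f'$ changes sign at least $2k-1$ times on $\R$, so $\lambda_{2k-1}\ge\rho^{-1}>1$ by Lemma \ref{osc}. The eigenfunctions $\phi_0,\phi_2,\dots,\phi_{2k-2}$ are even, and $\phi_0$ is a multiple of $f$. This leaves $k-1$ further expanding even directions.

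\section{Proof of Theorem \ref{thmC}}

The hypothesis says that
\begin{equation}\label{gap}
N\rho^{2k-2}>1>N\rho^{2k}.
\end{equation}
In high dimension the fixed points $1$ and $H$ hardly interact, and we shall find a critical point of $E$ close to
\[
\bar u=1+H.
\]
In this section constants depend only on $N$ and $d$, and $o(1)$ refers to $m\to\infty$. Put
\[
A=K_1=P,\qquad B=K_{H^{N-1}},\qquad \varepsilon^2=\|H\|_*^2=\int H^{N+1}d\gamma,\qquad d\pi=\varepsilon^{-2}H^{N+1}d\gamma .
\]
Write $B(Hw)=H\,Tw$, where $Tw=H^{-1}P(H^Nw)$. The operator $T$ is Markov and self-adjoint on $L^2(\pi)$. Its transition law at $x$ is Gaussian with mean $x/(N\rho)$. So, after a dilation independent of $m$ that takes $\pi$ to $\gamma$, it is the operator $P$ with $\rho$ replaced by $(N\rho)^{-1}<1$.

It follows that $\|B\|=1$, that $BH=H$, and that the radial eigenvalues of $B$ are $(N\rho)^{-2j}$. For a measurable set $U$ we have $\|K_{1_UH^{N-1}}\|=\|1_UT1_U\|_{L^2(\pi)\to L^2(\pi)}$. Lemma \ref{nelson}, applied to $P$ and to $T$, therefore gives a constant $c>0$ with
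\begin{equation}\label{sets}
\|K_{1_U}\|\le\gamma(U)^{c},\qquad \|K_{1_UH^{N-1}}\|\le\pi(U)^{c}.
\end{equation}

\begin{lem}\label{tensor}
We have $\varepsilon\le1$. There is $\delta>0$ such that
\begin{align}
&\|AB\|\le e^{-\delta m},\qquad \|K_{H^i}\|\le e^{-\delta m}&&(1\le i\le N-2),\label{t1}\\
&\|P(H^i)\|_*\le e^{-\delta m}\varepsilon,\qquad P(H^i)\le e^{-\delta m}\bar u&&(1\le i\le N-1).\label{t2}
\end{align}
\end{lem}

\begin{proof}
With $y=N\rho^2\in(1,N)$, direct integration gives
\[
\varepsilon^{4/m}=y^{\frac{N+1}{N-1}}\,\frac{N-y}{Ny-1}.
\]
This equals $1$ at $y=1$. Its logarithmic derivative is $\frac{N+1}{(N-1)y}-\frac{N^2-1}{(N-y)(Ny-1)}$, which is negative because $(N-y)(Ny-1)=(N-1)^2y-N(y-1)^2$.

The space $\cH$, the function $H$ and the operators in \eqref{t1} are $m$-th tensor powers of their one-dimensional versions. So for \eqref{t1} it suffices to show that the norms are less than $1$ when $m=1$. The operators $A$ and $B$ are compact positive contractions. They preserve the norm only on multiples of $1$ and of $H$, respectively. Hence $\|AB\|<1$. With $\theta=i/(N-1)$,
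\[
\int H^ih^2d\gamma\le\langle Ah,h\rangle_*^{1-\theta}\langle Bh,h\rangle_*^{\theta}<\|h\|_*^2\qquad(h\ne0).
\]
By compactness $\|K_{H^i}\|<1$.

The first bound in \eqref{t2} follows from $PH=ABH$ and $P(H^i)=K_{H^{i-1}}H$. For the second, Jensen's inequality gives $P(H^i)<(P(H^N))^{i/N}=H^{i/N}$. When $m=1$, the ratio of the two sides has the form $\alpha e^{-\alpha'x^2}$ and is less than $1$ everywhere. So it is at most $\alpha<1$. In dimension $m$ we obtain $P(H^i)\le\alpha^mH^{i/N}\le\alpha^m\bar u$.
\end{proof}

\begin{lem}\label{spec}
Let $\alpha\in\{1,N\}$. The ordered eigenvalues of $NA+\alpha B$ on $\Hr$ differ by $o(1)$, uniformly, from the decreasing rearrangement of
\[
\{N\rho^{2j}\}_{j\ge0}\cup\{\alpha(N\rho)^{-2j}\}_{j\ge0},
\]
counted with multiplicity.
\end{lem}

\begin{proof}
Define $J:\Hr\oplus\Hr\to\Hr$ by $J(h,h')=(NA)^{1/2}h+(\alpha B)^{1/2}h'$. Then $JJ^*=NA+\alpha B$ has the same nonzero eigenvalues as $J^*J$. The diagonal blocks of $J^*J$ are $NA$ and $\alpha B$. The off-diagonal blocks are $o(1)$, since $\|A^{1/2}B^{1/2}\|^2$ is the spectral radius of $AB$. The claim follows from the min-max principle.
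\end{proof}

We now use a truncation that depends on $x$. Set
\[
\overline M(x)=\begin{cases}2\bar u(x),&|x|\le m,\\ M,&|x|>m,\end{cases}
\qquad \widetilde\Theta(x,t)=\min\big(t_+,\overline M(x)\big)^N .
\]
For large $m$ we have $\overline M\ge2\bar u$ everywhere. The Lipschitz constant of $\widetilde\Theta(x,\cdot)$ is $N\overline M(x)^{N-1}$, and
\begin{equation}\label{Mbar}
\overline M^{N-1}\lesssim1+H^{N-1}+M^{N-1}1_{\{|x|>m\}}.
\end{equation}
Since $M=e^{O(m)}$ and $\gamma\{|x|>m\}\le e^{-cm^2}$, \eqref{sets} shows that the last term contributes an operator of norm $o(1)$. Let
\[
\eta=e^{-\delta m/2},\qquad \mathcal B=\{h\in\Hr:\|h\|_*\le\eta\varepsilon\}.
\]

\begin{lem}\label{small}
Let $h_1,h_2\in\mathcal B$ and $U=\{|h_1|+|h_2|>\eta^{1/2}\bar u\}$. If $|a|\lesssim\eta^{1/2}\bar u^{N-1}+1_U\overline M^{N-1}$, then $\|K_a\|=o(1)$, uniformly in $h_1$ and $h_2$.
\end{lem}

\begin{proof}
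By Chebyshev's inequality, $\gamma(U)\le4\eta\varepsilon^2\le4\eta$. Since $\|B\|=1$, we also have
\[
\pi(U)\le\varepsilon^{-2}\eta^{-1}\int H^{N-1}(|h_1|+|h_2|)^2d\gamma\le4\eta .
\]
Now use \eqref{sets}, \eqref{Mbar} and $\bar u^{N-1}\lesssim1+H^{N-1}$.
\end{proof}

\noindent\emph{Step 1: a critical point of the truncated energy.}
Let
\[
\widetilde E(u)=\frac12\|u\|_*^2-\int\!\!\int_0^{u(x)}\widetilde\Theta(x,t)\,dt\,d\gamma(x),\qquad \nabla\widetilde E(u)=u-P\widetilde\Theta(\cdot,u).
\]
By \eqref{t2},
\[
\|\nabla\widetilde E(\bar u)\|_*=\Big\|\sum_{i=1}^{N-1}\binom NiP(H^i)\Big\|_*\lesssim\eta^2\varepsilon .
\]
By \eqref{gap}, the inequality $N\rho^2>1$ and Lemma \ref{spec}, the operator $L=I-NA-NB$ is invertible on $\Hr$, with $\|L^{-1}\|\lesssim1$.

For $h_1,h_2\in\mathcal B$, write $\widetilde\Theta(\cdot,\bar u+h_1)-\widetilde\Theta(\cdot,\bar u+h_2)=a(h_1-h_2)$, where $a$ is the average of $\partial_t\widetilde\Theta$ along the segment. Then $0\le a\le N\overline M^{N-1}$, and $a=N\bar u^{N-1}(1+O(\eta^{1/2}))$ outside $U$. Expanding $\bar u^{N-1}$ and using \eqref{t1} and Lemma \ref{small}, we get
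\begin{equation}\label{hess}
\|K_a-NA-NB\|=o(1).
\end{equation}
So for large $m$, the map $h\mapsto h-L^{-1}\nabla\widetilde E(\bar u+h)$ is a contraction of $\mathcal B$ into itself. We obtain a radial function
\[
f=\bar u+h,\qquad h\in\mathcal B,\qquad f=P\widetilde\Theta(\cdot,f).
\]
It is bounded, continuous and positive.

\medskip
\noindent\emph{Step 2: a pointwise bound on $D=\{|x|\le m\}$.}
We have
\[
h=P\big(\widetilde\Theta(\cdot,f)-\bar u^N\big)+\sum_{i=1}^{N-1}\binom NiP(H^i).
\]
For $x\in D$, the region $|y|>m$ contributes at most $M^Ne^{-cm^2}$ to the first term. On $D$, the difference $|\widetilde\Theta(\cdot,f)-\bar u^N|$ is bounded both by $C\bar u^N$ and by $C\bar u^{N-1}|h|$. By \eqref{t2}, the function $w=|h|1_D$ therefore satisfies
\begin{equation}\label{w}
w\le C\bar u,\qquad w\le C(A+B)w+C\eta^2\bar u .
\end{equation}
Here $A$ and $B$ act as integral operators with positive kernels. From $A1=1$, $BH=H$ and \eqref{t2} we get
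\[
A\bar u\le2\bar u,\qquad B\bar u\le2\bar u,\qquad AB\bar u\le3\eta^2\bar u,\qquad BA\bar u\le3\eta^2\bar u .
\]
Iterate \eqref{w} $t$ times. Every product containing both $A$ and $B$ gains a factor $\eta^2$, so
\[
w\le C^t\big(A^tw+B^tw+\eta^2\bar u\big).
\]
Take $t=\lceil C_2\log m\rceil$ with $C_2$ large. Then \eqref{pt}, applied to $P$ and to $T$, gives on $D$
\[
A^tw\lesssim\|h\|_2\le\eta,\qquad B^tw=H\,T^t(w/H)\lesssim H\|h/H\|_{L^2(\pi)}\le\eta H .
\]
Since $C^t$ is polynomial in $m$, we conclude that for large $m$
\begin{equation}\label{close}
\tfrac12\bar u\le f\le\tfrac32\bar u\qquad\text{on }D.
\end{equation}
In particular, $f(0)\ge(1+h_0)/2>1$.

\medskip
\noindent\emph{Step 3: counting zeros and removing the truncation.}
The function $g=f-1$ is nonzero and satisfies $g=K_qg$, where now
\[
q=\frac{\widetilde\Theta(\cdot,f)-1}{f-1},\qquad 0<q\le N\overline M^{N-1},
\]
with $q=N$ where $f=1$. Outside the set $\{|h|>\eta^{1/2}\bar u\}$ we have $q=\sum_{i=0}^{N-1}\bar u^i+O(\eta^{1/2}\bar u^{N-1})$. As a polynomial in $H$, this sum has constant term $N$ and leading term $H^{N-1}$. By \eqref{t1} and Lemma \ref{small},
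\[
\|K_q-NA-B\|=o(1).
\]
Apply Lemma \ref{spec} with $\alpha=1$. By \eqref{gap}, the list there has exactly $k$ entries larger than $1$, followed by a single entry equal to $1$. The list does not depend on $m$. So for large $m$, the eigenvalue $1$ of $K_q$ must be $\lambda_k$.

By Lemma \ref{osc}, $g$ has exactly $k$ zeros and changes sign at each. Since $g(0)>0$ and $k$ is odd, $f<1$ outside a ball.

Let $F=\widetilde\Theta(\cdot,f)$. By \eqref{close}, $F=f^N$ on $D$, while $F=\min(f,M)^N$ outside $D$. Lemma \ref{trunc} gives $f\le M$. Hence $F=f^N$ everywhere, and $f$ is a fixed point of $\cR$ of order $k$.

\medskip
\noindent\emph{Step 4: spectrum and energy.}
Since $0<f\le\overline M$, the estimate \eqref{hess} also holds for $a=Nf^{N-1}$. By Lemma \ref{spec} with $\alpha=N$, the linearization $K_{Nf^{N-1}}$ has exactly $k+1$ radial eigenvalues larger than $1$, and all the others are less than $1$.

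The energies $E$ and $\widetilde E$ agree at $f$ and at $\bar u$. By \eqref{Mbar}, the gradient $\nabla\widetilde E$ has Lipschitz constant $O(1)$, and it vanishes at $f$. Therefore $E(f)=E(\bar u)+O(\eta^2\varepsilon^2)$. Since $\langle1,H\rangle_*=\int H\,d\gamma$,
\[
E(\bar u)=E(1)+E(H)-\frac1{N+1}\sum_{i=2}^N\binom{N+1}i\int H^id\gamma .
\]
For $2\le i\le N$, \eqref{t2} gives $\int H^id\gamma=\langle P(H^{i-1}),H\rangle_*\le\eta^2\varepsilon^2$. Also $E(H)=\frac{N-1}{2N+2}\,\varepsilon^2$. Thus
\[
E(f)=E(1)+\Big(\frac{N-1}{2N+2}+o(1)\Big)\varepsilon^2>E(1)
\]
for large $m$. This proves Theorem \ref{thmC}. \qed

\end{document}
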